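# Absolutely continuous spectrum on hyperbolic lattices and for noncommutative polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that periodic finite-range operators on hyperbolic lattices have no singular continuous spectrum, even with an arbitrary magnetic flux. Their density of states is locally bounded outside a finite set. In particular, the adjacency operator of every regular tiling of the hyperbolic plane has purely absolutely continuous spectrum. The same method shows that every nonconstant self-adjoint polynomial in variables of finite free Fisher information, or in free absolutely continuous variables, has an absolutely continuous law.

## 1. Introduction

### Hyperbolic lattices

The spectral type of the adjacency operator of a regular hyperbolic tiling is a basic open problem; see Keller, Lenz and Warzel [KLW, §3.2]. The best previous results that I know of are the following.

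- There are no finitely supported eigenfunctions [KLPS].
- Nonscalar elements of the group algebra of a surface group have no eigenvalues, because the strong Atiyah conjecture holds for these groups [JL].
- Nachmias [N] proved that no regular hyperbolic tiling has an $\ell^2$ eigenfunction.
- Bordenave [Bo] proved the bound $\mu(I)=O(1/\log(1/|I|))$ for a class of spectral measures that includes the standard Cayley graphs of surface groups. Nachmias notes that it extends to all regular tilings.

These results leave open the possibility of singular continuous spectrum. It is known to be absent for virtually abelian and virtually free groups; see the discussion in [Bo]. Becker and Oltman [BO] obtain absolutely continuous spectrum on the $\{4,5\}$ tiling for random potentials with a density, a setting that excludes periodic operators.

Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\ge2$. Let $\sigma:\Gamma\times\Gamma\to\mathbb T$ be a normalized 2-cocycle, and define unitaries on $\ell^2\Gamma$ by $u_x\delta_{x'}=\sigma(x,x')\delta_{xx'}$. The case $\sigma=1$ is the regular representation. General $\sigma$ describes a magnetic field [CHMM].

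**Theorem A.** *Let $Y=\sum_xY_x\otimes u_x$ be a self-adjoint finite sum acting on $\mathbb C^m\otimes\ell^2\Gamma$, with $Y_x\in M_m(\mathbb C)$. Let*
$$\mu(B)=\sum_i\langle 1_B(Y)(e_i\otimes\delta_e),e_i\otimes\delta_e\rangle .$$
*There is a finite set $Z\subset\mathbb R$ such that $\mu$ has a locally bounded density on $\mathbb R\setminus Z$. In particular, $Y$ has no singular continuous spectrum and only finitely many eigenvalues.*

The statement fails in genus one. The Harper operator on $\mathbb Z^2$ with irrational flux has a Cantor spectrum of measure zero [AK].

**Corollary B.**

1. *Let $G$ be a discrete cocompact group of isometries of $\mathbb H^2$, and let $\mathcal V\subset\mathbb H^2$ be a finite union of orbits. No $G$-invariant self-adjoint operator of finite range on $\ell^2(\mathcal V)$ has singular continuous spectrum.*
2. *If $1/p+1/q<1/2$, the adjacency operator of the $\{p,q\}$ tiling has purely absolutely continuous spectrum.*
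3. *Every nonscalar self-adjoint element of $\mathbb C\Gamma$ has purely absolutely continuous spectrum on $\ell^2\Gamma$. This includes the adjacency operator of every locally finite Cayley graph of $\Gamma$.*

*Proof.* By Selberg's lemma, $G$ has a torsion-free, orientation-preserving subgroup of finite index. This is a surface group of genus at least two, and it acts freely on $\mathcal V$, with orbit representatives $o_1,\dots,o_m$. The identification $(i,x)\mapsto x^{-1}o_i$ puts the operator in the form of Theorem A, which proves (1). Eigenvalues are excluded in (2) by [N, Theorem 1.1], and in (3) by [JL]. ∎

### Noncommutative polynomials

Let $X=(X_1,\dots,X_n)$ be self-adjoint elements of a von Neumann algebra with a faithful normal tracial state $\tau$. Let $\partial_j$ be the free difference quotients, that is, the derivations with $\partial_jx_i=\delta_{ij}1\otimes1$. The tuple has *finite free Fisher information* [V] if there are conjugate variables $\xi_j\in L^2(W^*(X))$ with
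$$\tau(\xi_j\,p(X))=(\tau\otimes\tau)((\partial_jp)(X))$$
for all polynomials $p$.

Under this hypothesis, the law of a nonconstant self-adjoint polynomial has no atoms [CS, MSW], and its distribution function is Hölder continuous [BM]. Under the stronger hypothesis of a bounded dual system, absolute continuity was known for polynomials homogeneous in each variable [CS] and for certain linear pencils [MSY].

For freely independent variables without atoms, such polynomials again have no atoms [SS, CS]. Singular continuous parts had been excluded for free variables with algebraic Cauchy transforms [SS, An], and for special polynomials such as the sum, for which Belinschi [Be] allows arbitrary nondegenerate laws.

**Theorem C.** *Let $P\in M_m(\mathbb C\langle x_1,\dots,x_n\rangle)$ be self-adjoint, and let $\mu$ be the spectral distribution of $P(X)$.*

*(a) There is a finite set $Z_P$, depending only on $P$, such that $\mu$ has a density in $L^3_{\rm loc}$ on $\mathbb R\setminus Z_P$ whenever $X$ has finite free Fisher information.*

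*(b) If the $X_j$ are freely independent and their laws have no singular continuous part, then $\mu$ has no singular continuous part.*

Combine this with the absence of atoms quoted above. For $m=1$ and nonconstant $P$, the law $\mu$ is then absolutely continuous whenever $X$ has finite free Fisher information, or consists of free absolutely continuous variables. The first case includes $q$-Gaussians for all $-1<q<1$ [MS].

### Method

The starting point is Anshelevich's operator [A]
$$L_\nu f=(\mathrm{id}\otimes\nu)\partial f=\int\frac{f(x)-f(y)}{x-y}\,d\nu(y).$$
His idea is that integrating out one leg of a derivation produces an operator on the original Hilbert space that behaves like a derivative. When $\nu$ has an $L^3$ density, he shows that $L_\nu$ is bounded from $L^\infty$ to $L^2$ and is skew-symmetric up to the conjugate variable.

We use operators of this kind in a virial estimate. On a surface group, the construction applied to suitable derivations gives bounded operators (Lemma 3). At an energy $\lambda$ where the spectral measure concentrates, the estimate produces an eigenvector satisfying a Lagrange multiplier equation. Nonamenability forces the multiplier to have finite rank. Thus $\lambda$ is a critical value of a polynomial in boundedly many real variables, and only finitely many values are possible.

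Commutator estimates of this type go back to Putnam, Kato and Mourre. Charlesworth and Shlyakhtenko [CS] used a dual system to show that a cyclic derivative vanishes on the singular spectrum. Our argument works at one energy at a time. We also use Fox's free differential calculus and the standard exponential decay of inverses of banded operators.

## 2. Common tools

Inner products are linear in the first variable, and $|y\rangle\langle z|$ is the operator $\langle\cdot,z\rangle y$. We write $HS$ for the Hilbert–Schmidt class, with inner product $\langle\cdot,\cdot\rangle_2$. Intervals are bounded and have positive length. The notation $I_\nu\to\lambda$ means that both endpoints tend to $\lambda$.

Let $M$ be a von Neumann algebra with faithful normal tracial state $\tau$, acting on the left on $L^2(M)$. Let $\Pi=|1\rangle\langle1|$. Let $Y\in M_m(M)$ be self-adjoint, with spectral projections $E(B)$, and put $\mu(B)=\sum_i\tau(E(B)_{ii})$. By faithfulness, $\mu$ and $E$ have the same null sets.

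Fix an interval $I$ with $\mu(I)>0$ and write $E=E(I)$. Let $M$ act diagonally on $H=L^2(M)^m$. Consider the normalized rows
$$v_i^I=\mu(I)^{-1/2}(E_{i1},\dots,E_{im})\in H .$$
Since $E$ is a projection and $\tau$ is a trace,
$$\langle av_i^I,v_k^I\rangle=\tau(aE_{ik})/\mu(I)\qquad(a\in M).\tag{1}$$
Thus $v^I=(v_i^I)\in H^m$ is a unit vector. Moreover,
$$\|(Y-\lambda)v^I\|^2=\mu(I)^{-1}\int_I(t-\lambda)^2\,d\mu(t).$$

A *test* is a tuple $\theta=(a,b,k,l)$ with $a,b\in M$ and $1\le k,l\le m$. It determines an operator on $H$ and two vectors in $L^2(M)^m$:
$$T_\theta^I=|bv_l^I\rangle\langle av_k^I|,\qquad \varphi=\varphi^I_\theta=(E_{ik}a^*)_{i},\qquad \psi=\psi^I_\theta=(E_{il}b^*)_{i}.$$
For $p',p''\in M$ we have
$$\langle p'\,\Pi\,p''\varphi_i,\psi_{i'}\rangle=\mu(I)^2\,\langle p'\,T_\theta^I\,p''v_i^I,v_{i'}^I\rangle .\tag{2}$$
Indeed, by (1) both sides equal $\tau(a^*p''E_{ik})\,\tau(p'bE_{li'})$.

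The vectors $\varphi,\psi$ lie in the range of $E$. Their norms are at most $\|a\|\mu(I)^{1/2}$ and $\|b\|\mu(I)^{1/2}$. Let $D$ be a bounded operator on $L^2(M)$, acting diagonally. Subtracting the midpoint of $I$ from $Y$ gives the **virial estimate**
$$\mu(I)^{-2}\,|\langle[D,Y]\varphi,\psi\rangle|\le\|D\|\,\|a\|\,\|b\|\,\frac{|I|}{\mu(I)}.\tag{3}$$

**Lemma 1.** *Let $\mathcal A\subset M$ be a separable unital C\*-algebra containing the entries of $Y$. Let $I_\nu\to\lambda$ with $\mu(I_\nu)>0$. After passing to a subsequence, there are a representation $\pi$ of $\mathcal A$ on a Hilbert space $\mathcal H$ and a unit vector $v\in\mathcal H^m$ such that*
$$\langle av_i^{I_\nu},v_k^{I_\nu}\rangle\to\langle\pi(a)v_i,v_k\rangle\qquad(a\in\mathcal A).$$
*The vectors $\pi(a)v_i$ span a dense subspace, and $\pi(Y)v=\lambda v$.*

*Proof.* A diagonal argument makes all the inner products converge. On $\mathcal A^m$ use the Hilbert seminorm $\lim_\nu\|\sum_ia_iv_i^{I_\nu}\|$. Left multiplication by $a$ has norm at most $\|a\|$. Separation and completion give $\mathcal H$, $\pi$ and $v$. Finally, $\|(\pi(Y)-\lambda)v\|=\lim\|(Y-\lambda)v^{I_\nu}\|=0$. ∎

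For tests with $a,b\in\mathcal A$, put $T_\theta=|\pi(b)v_l\rangle\langle\pi(a)v_k|$. These operators span a dense subspace of $HS(\mathcal H)$.

**Lemma 2.** *A real polynomial restricted to a finite product of Euclidean spaces, spheres and unitary groups has finitely many critical values.*

*Proof.* The set of critical values is semialgebraic by the Tarski–Seidenberg theorem, so it is a finite union of points and intervals. It has measure zero by Sard's theorem. ∎

## 3. Proof of Theorem A

### 3.1. Cocycles

Put $n=2g$. Let $\mathbb F$ be the free group on $s_1,\dots,s_n$. Then $\Gamma$ is its quotient by the relator
$$R=[s_1,s_2]\cdots[s_{n-1},s_n],\qquad [s,t]=sts^{-1}t^{-1}.$$
Let $M$ be generated by the $u_x$, with $\tau=\langle\,\cdot\,\delta_e,\delta_e\rangle$. We identify $L^2(M)$ with $\ell^2\Gamma$ by $u_x\leftrightarrow\delta_x$.

Write $u=(u_{s_1},\dots,u_{s_n})$. For $w\in\mathbb F$ with image $x\in\Gamma$, the operator $w(u)$ is a unimodular multiple of $u_x$. In particular, $R(u)=\zeta$ is a scalar of modulus one. Lifting and symmetrizing, we write
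$$Y=P(u),\qquad P=P^*=\sum_wP_w\otimes w\in M_m(\mathbb C\mathbb F).$$

Given a left $\mathbb C\mathbb F$-module and an $n$-tuple $f$ of its elements, let $c_f$ be the unique map on $\mathbb F$ with
$$c_f(s_j)=f_j,\qquad c_f(ww')=c_f(w)+w\,c_f(w').$$
Then $c_f(w)$ is a sum of $|w|$ terms $\pm w'f_j$, where $w'$ is a prefix of $w$. For a $\Gamma$-module,
$$c_f(R)=\sum_jr_jf_j,\qquad r_j=\alpha_j-\beta_j\in\mathbb Z\Gamma .$$
Here $\alpha_j$ is the prefix of $R$ preceding the letter $s_j$, and $\beta_j$ is the prefix ending with $s_j^{-1}$. If $c_f(R)=0$, then $c_f$ vanishes on the normal closure of $R$, so it descends to $\Gamma$.

A tuple $V$ of $n$ unitaries on a Hilbert space makes its bounded operators an $\mathbb F$-module by conjugation. For a tuple $T$ of bounded operators,
$$\frac{d}{dt}\Big|_{t=0}w(e^{tT_1}V_1,\dots,e^{tT_n}V_n)=c_T(w)\,w(V).$$
The corresponding derivative of $\langle P(V)v,v\rangle$ is
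$$\ell_{V,v}(T)=\sum_w\big\langle\big(P_w\otimes c_T(w)w(V)\big)v,v\big\rangle .$$
It is complex linear in $T$, and it is real when all $T_j$ are skew-adjoint. It is a finite linear combination, determined by $P$, of terms
$$\langle T_j\,w''(V)v_i,\;w'(V)^{-1}v_{i'}\rangle,\tag{4}$$
where $w'w''$ is a splitting of a reduced word occurring in $P$.

### 3.2. Bounded analogues of Anshelevich's operator

In the untwisted reduced C\*-algebra $C_r^*\Gamma$, set
$$\Delta=\sum_jr_jr_j^*=\sum_j(2-t_j-t_j^{-1}),\qquad t_j=\alpha_j\beta_j^{-1}.$$
With $\gamma=s_1s_2$, direct computation gives $t_1=\gamma s_2^{-1}\gamma^{-1}$ and $t_2=\gamma s_1\gamma^{-1}$.

The elements $s_1,s_2$ freely generate a subgroup of $\Gamma$. To see this, map $\Gamma$ to the free group on $a,b$ by $s_1,s_4\mapsto a$ and $s_2,s_3\mapsto b$, killing the other generators. Kesten's theorem [K] therefore gives $\|t_1+t_1^{-1}+t_2+t_2^{-1}\|=2\sqrt3$. Hence
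$$\kappa\le\Delta\le4n,\qquad\kappa=4-2\sqrt3>0 .$$
Consequently the series
$$\Delta^{-1}=\frac1{4n}\sum_{k\ge0}\Big(1-\frac\Delta{4n}\Big)^k\tag{5}$$
converges geometrically in norm. Define
$$Q_{ij}=\delta_{ij}-r_i^*\Delta^{-1}r_j .$$
Then $Q_{ij}^*=Q_{ji}$ and $\sum_ir_iQ_{ij}=0$.

Regard $C_r^*\Gamma$ as a $\Gamma$-module by left multiplication. For $\omega\in C_r^*\Gamma$, write $\omega(x)=\langle\omega\delta_e,\delta_x\rangle$. Let $\mathsf m(\omega)$ be pointwise multiplication by this function on $\ell^2\Gamma$. It satisfies $\|\mathsf m(\omega)\|\le\|\mathsf m(\omega)\|_2\le\|\omega\|$.

**Lemma 3.** *Let $f=(Q_{1j},\dots,Q_{nj})$ be a column of $Q$. There is a bounded operator $L$ on $\ell^2\Gamma$ such that*
$$[L,w(u)]=\mathsf m(c_f(w))\,w(u)\qquad(w\in\mathbb F).$$

*Proof.* Since $c_f(R)=0$, the cocycle descends to $\Gamma$. Put $h(x)=c_f(x)(x)$. The cocycle identity gives
$$h(x'x)-h(x)=c_f(x')(x'x).$$
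This is the required commutation relation for the operator $L$ of multiplication by $h$.

It remains to show that $h$ is bounded. The $k$th power in (5) has norm at most $(1-\kappa/4n)^k$ and is supported on elements of word length $O(k)$. Hence $|f_i(x)|\le Ce^{-\varepsilon|x|}$ for some $C,\varepsilon>0$. We have $h(e)=0$ and $h(s_ix)-h(x)=f_i(s_ix)$. Summing along a geodesic from $e$ gives $|h|\le C\sum_{k\ge0}e^{-\varepsilon k}$. ∎

This is Anshelevich's construction. The map $\partial u_x=\mathsf m(c_f(x))u_x$ is a derivation into $HS(L^2M)\cong L^2M\otimes L^2M$, where $a\Pi b\leftrightarrow a\otimes b$. Under this identification, $L=(\mathrm{id}\otimes\tau)\partial$.

### 3.3. The Lagrange multiplier equation

Call $\lambda$ a *concentration point* if there are intervals $I_\nu\to\lambda$ with $\mu(I_\nu)/|I_\nu|\to\infty$. Every other point has a neighbourhood in which $\mu(I)\le C|I|$ for all intervals, so $\mu$ has a bounded density there. It therefore suffices to prove that there are finitely many concentration points.

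Fix a concentration point $\lambda$. Apply Lemma 1 with $\mathcal A=C^*(u)$, and put $U=\pi(u)$ and $\ell=\ell_{U,v}$. Then
$$R(U)=\zeta,\qquad P(U)v=\lambda v.$$

Conjugation by $u_x$ defines a unitary representation $\rho$ of $\Gamma$ on $HS(H)$, since the scalars $\sigma$ cancel. Likewise, conjugation by $\pi(u_x)$ defines a unitary representation $\rho_\infty$ on $HS(\mathcal H)$.

**Lemma 4.** *Both $\rho$ and $\rho_\infty$ extend to representations of $C_r^*\Gamma$.*

*Proof.* The operators $u_x|\delta_e\rangle\langle\delta_{x'}|u_x^*$, for $x,x'\in\Gamma$, form an orthonormal basis of $HS(\ell^2\Gamma)$. Thus $\rho$ is a multiple of the regular representation.

Let $S$ be a finite linear combination of the $T_\theta$, and let $S_\nu$ be the same combination of the $T_\theta^{I_\nu}$. Conjugation by $u_x$ changes the test $(a,b,k,l)$ to $(u_xa,u_xb,k,l)$. By Lemma 1, Hilbert–Schmidt inner products of test operators converge. So for $\omega\in\mathbb C\Gamma$,
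$$\|\rho_\infty(\omega)S\|_2=\lim\|\rho(\omega)S_\nu\|_2\le\|\omega\|_{C_r^*\Gamma}\lim\|S_\nu\|_2=\|\omega\|_{C_r^*\Gamma}\|S\|_2 .$$
Such $S$ are dense. ∎

By (4), we can write
$$\ell(T)=\sum_j\langle T_j,J_j\rangle_2\qquad(T\in HS(\mathcal H)^n),$$
where each $J_j$ has rank at most a number $k_0$ depending only on $P$. Since $\ell$ is real on skew-adjoint tuples, each $J_j$ is skew-adjoint.

**Lemma 5.** *There is a skew-adjoint $F\in HS(\mathcal H)$ with $J_j=\rho_\infty(r_j^*)F$ for all $j$.*

*Proof.* Fix a test $\theta$ with $a,b\in\mathcal A$. For $x\in\Gamma$ we have $\mathsf m(x)=u_x\Pi u_x^*$. Thus (2) gives
$$\langle\mathsf m(\omega)w(u)\varphi_i,\psi_{i'}\rangle=\mu(I)^2\big\langle(\rho(\omega)T_\theta^I)\,w(u)v_i^I,v_{i'}^I\big\rangle$$
for $\omega\in\Gamma$. By linearity and continuity, this holds for all $\omega\in C_r^*\Gamma$.

For $f\in(C_r^*\Gamma)^n$ define
$$\Phi_I(f)=\ell_{u,v^I}\big(\rho(f_1)T_\theta^I,\dots,\rho(f_n)T_\theta^I\big).$$
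The map $\omega\mapsto\rho(\omega)T_\theta^I$ is a module map, so it sends $c_f$ to the cocycle of the displayed tuple. Therefore
$$\mu(I)^2\,\Phi_I(f)=\sum_w\big\langle\big(P_w\otimes\mathsf m(c_f(w))w(u)\big)\varphi,\psi\big\rangle .$$
If $f$ is a column of $Q$, the right side equals $\langle[L,Y]\varphi,\psi\rangle$ by Lemma 3. The virial estimate (3) then gives $\Phi_{I_\nu}(f)\to0$.

On the other hand, (4) gives $|\Phi_I(f)|\le C_P\|a\|\|b\|\max_j\|f_j\|$, uniformly in $I$. For $f\in(\mathbb C\Gamma)^n$, Lemma 1 gives
$$\Phi_{I_\nu}(f)\to\ell\big(\rho_\infty(f_1)T_\theta,\dots,\rho_\infty(f_n)T_\theta\big).$$
By the uniform bound and Lemma 4, this convergence extends to all $f\in(C_r^*\Gamma)^n$.

We conclude that $\sum_i\langle\rho_\infty(Q_{ij})T_\theta,J_i\rangle_2=0$ for all $j$ and $\theta$. By density, $\sum_i\rho_\infty(Q_{ji})J_i=0$. This is the required equation, with
$$F=\sum_i\rho_\infty(\Delta^{-1}r_i)J_i .$$
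By (5), $F$ is a limit of real linear combinations of unitary conjugates of the $J_i$. Hence it is skew-adjoint. ∎

### 3.4. The multiplier has bounded rank

**Lemma 6.** $\operatorname{rank}F\le K:=\lfloor4nk_0/\kappa\rfloor$.

*Proof.* Put $F_j=\rho_\infty(t_j)F$. Since $\alpha_jr_j^*=1-t_j$, Lemma 5 gives
$$F-F_j=\rho_\infty(\alpha_j)J_j ,$$
which has rank at most $k_0$.

For $\varepsilon>0$, let
$$G=F(F+\varepsilon)^{-1}=1-\varepsilon(F+\varepsilon)^{-1}.$$
Since $F$ is skew-adjoint, $G$ is a Hilbert–Schmidt contraction. The map $\rho_\infty(t_j)$ is conjugation by a unitary, so the resolvent identity gives
$$G-\rho_\infty(t_j)G=\varepsilon(F+\varepsilon)^{-1}(F-F_j)(F_j+\varepsilon)^{-1}.$$
The right side has rank at most $k_0$, and the left side has operator norm at most $2$. By Lemma 4, $\rho_\infty(\Delta)\ge\kappa$. Hence
$$\kappa\|G\|_2^2\le\langle\rho_\infty(\Delta)G,G\rangle_2=\sum_j\|G-\rho_\infty(t_j)G\|_2^2\le4nk_0 .$$
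If $\phi_p$ are the nonzero singular values of $F$, then $\|G\|_2^2=\sum_p\phi_p^2/(\phi_p^2+\varepsilon^2)$. This increases to $\operatorname{rank}F$ as $\varepsilon\downarrow0$. ∎

### 3.5. Reduction to finite dimensions

Write $F=\sum_{p=1}^K|y_p\rangle\langle z_p|$, allowing zero vectors. For $T\in HS(\mathcal H)^n$, Lemma 5 now reads
$$\ell(T)=\langle c_T(R),F\rangle_2=\sum_p\langle c_T(R)z_p,y_p\rangle .\tag{6}$$

Let $d$ bound the lengths of $R$ and of all words in $P$. Let $W_0$ be the span of all the $v_i,y_p,z_p$. Put
$$W_k=\operatorname{span}\{w(U)W_0:|w|\le k\},\qquad W=W_d .$$
Then $N=\dim W\le N_0:=(m+2K)(2n+1)^d$.

The operator $U_j$ maps $W\cap U_j^{-1}W$ isometrically into $W$. Extend this restriction to a unitary $V_j$ of $W$. Then $V_j^{\pm1}=U_j^{\pm1}$ on $W_{d-1}$, and so
$$w(V)=w(U)\ \text{ on }W_0\qquad(|w|\le d).\tag{7}$$

Identify $W$ with $\mathbb C^N$. On $\mathrm U(N)^n\times S^{2mN-1}\times(\mathbb C^N)^{2K}$ consider the real polynomial
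$$\Lambda_N(V,v,y,z)=\langle P(V)v,v\rangle-\operatorname{Re}\sum_{p=1}^K\big\langle(\bar\zeta R(V)-1)z_p,y_p\big\rangle .$$
The point just constructed is a critical point with value $\lambda$, as we now check.

- **The variable $v$.** By (7), $P(V)v=\lambda v$. Since $P(V)$ is self-adjoint, the derivative along the sphere vanishes. The first term of $\Lambda_N$ equals $\lambda$.
- **The variables $y,z$.** By (7), the unitary $\bar\zeta R(V)$ fixes every $y_p$ and $z_p$. So does its adjoint. Thus the second term vanishes, together with its derivatives in $y$ and $z$.
- **The variable $V$.** Every tangent vector is given by $e^{tT_j}V_j$ with $T_j$ skew-adjoint on $W$. The derivative is
$$\ell_{V,v}(T)-\operatorname{Re}\sum_p\bar\zeta\,\langle c_T(R)R(V)z_p,y_p\rangle .$$
It is built from terms $\langle T_jw''(V)\eta,w'(V)^{-1}\eta'\rangle$ with $\eta,\eta'\in W_0$ and $|w'|,|w''|\le d$. By (7), it is unchanged if we replace $V$ by $U$ and extend $T_j$ by zero. Since $R(U)=\zeta$, equation (6) shows that it equals $\ell(T)-\operatorname{Re}\ell(T)=0$.

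The number $N_0$ and the polynomials $\Lambda_1,\dots,\Lambda_{N_0}$ do not depend on $\lambda$. Every concentration point is a critical value of one of them. By Lemma 2 there are finitely many concentration points, which proves Theorem A. ∎

## 4. Proof of Theorem C

Take $M=W^*(X)$ and $Y=P(X)$, and normalize $\mu$ as in §2. We write $\partial_jp=\sum p'\otimes p''$. For a self-adjoint tuple $A$ on a Hilbert space, define
$$\ell^j_{A,v}(T)=\frac d{dt}\Big|_{t=0}\langle P(A_1,\dots,A_j+tT,\dots,A_n)v,v\rangle .$$
Explicitly,
$$\ell^j_{A,v}(T)=\sum_{i,i'}\sum\langle p'(A)\,T\,p''(A)v_i,v_{i'}\rangle,$$
where the inner sum expands $\partial_jP_{i'i}$.

Let $\mathcal M$ be the set of monomials of degree at most $\deg P$. For a limit $(\pi,v)$ from Lemma 1, put
$$W=\operatorname{span}\{\pi(w(X))v_i:w\in\mathcal M,\ 1\le i\le m\},$$
and let $A_j$ be the compression of $\pi(X_j)$ to $W$. Induction on the degree gives $w(A)v_i=\pi(w(X))v_i$ for $w\in\mathcal M$. Hence
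$$\dim W\le m|\mathcal M|,\qquad P(A)v=\lambda v,\qquad \ell^j_{A,v}(T)=\ell^j_{\pi(X),v}(T)\quad(T\in B(W)).\tag{8}$$

### 4.1. Finite free Fisher information

The $X_j$ satisfy no polynomial relation [MSW]. So the operators
$$L_j=(\mathrm{id}\otimes\tau)\partial_j$$
are well defined on $\mathbb C\langle X\rangle$. They are the multivariable version of the operator in [A]. Dabrowski's inequality [D], also stated in [BM, §2.3], says that
$$\|L_jp\|_2\le2\|\xi_j\|_2\,\|p\|.\tag{9}$$
The $\xi_j$ are self-adjoint. Put $L_j^\dagger b=b\xi_j-L_jb$. The conjugate relation applied to $b^*a$, and the Leibniz rule, give
$$\langle L_ja,b\rangle=\langle a,L_j^\dagger b\rangle,\qquad L_j(pa)-pL_ja=\sum p'\,\Pi\,p''a\tag{10}$$
for polynomials $a,b,p$.

These operators extend to $M$. Given $a\in M$, use Kaplansky's theorem to choose polynomials $a_k\to a$ strongly with $\|a_k\|\le\|a\|$. By (9) and the first identity in (10), $L_ja_k$ converges weakly to a limit that depends only on $a$. Call it $L_ja$. Passing to limits in one variable at a time, (9) holds on $M$, and (10) holds for all $a,b\in M$ and polynomial $p$.

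Let $Z_P$ be the set of critical values of the polynomials $\langle P(A)v,v\rangle$ on $(M_N^{\rm sa})^n\times S^{2mN-1}$, for $N\le m|\mathcal M|$. It is finite by Lemma 2. Let $\Theta$ be the finite set of tests whose entries $a,b$ are evaluations of monomials in $\mathcal M$.

Fix a compact interval $\Omega\subset\mathbb R\setminus Z_P$. We claim that there is $c>0$ such that
$$\max_{j,\ \theta\in\Theta}|\ell^j_{X,v^I}(T^I_\theta)|\ge c\tag{11}$$
for all sufficiently short intervals $I\subset\Omega$ with $\mu(I)>0$. Otherwise Lemma 1 gives a limit at some $\lambda\in\Omega$ with $\ell^j_{\pi(X),v}(T_\theta)=0$ for all $j$ and $\theta\in\Theta$. These $T_\theta$ span $B(W)$. By (8), $(A,v)$ is then a critical point with value $\lambda$, a contradiction.

Let $t$ be the midpoint of $I$. The entries of $\varphi$ and $\psi$ belong to $M$, so (2) and (10) give
$$\mu(I)^2\ell^j_{X,v^I}(T_\theta^I)=\langle(Y-t)\varphi,L_j^\dagger\psi\rangle-\langle L_j\varphi,(Y-t)\psi\rangle .$$
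Define
$$\beta(I)=\sum_{j,\ \theta\in\Theta}\big(\|L_j\varphi_\theta^I\|^2+\|L_j^\dagger\psi_\theta^I\|^2\big).$$
By (11), $c\,\mu(I)^2\le C|I|\,\mu(I)^{1/2}\beta(I)^{1/2}$. Equivalently,
$$\mu(I)^3/|I|^2\le C'\beta(I).$$

Partition $\Omega$ into sufficiently short intervals, and discard those of $\mu$-measure zero. For any choice of signs, $\|\sum_I\pm E(I)\|\le1$. So the entries of $\sum_I\pm\varphi_\theta^I$ have operator norm at most $\|a\|$. Applying (9) and averaging over independent signs gives
$$\sum_I\|L_j\varphi_\theta^I\|^2\le4m\|\xi_j\|_2^2\|a\|^2 .$$
The same argument applies to $L_j^\dagger\psi_\theta^I$. Hence $\sum_I\mu(I)^3/|I|^2$ is bounded independently of the partition.

This sum is the cube of the $L^3$ norm of the step function $\sum_I\frac{\mu(I)}{|I|}1_I$. As the mesh tends to zero, these densities converge weakly as measures to $\mu|_\Omega$. Weak compactness in $L^3$ shows that $\mu|_\Omega$ has an $L^3$ density. This proves (a). ∎

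### 4.2. Freely independent variables

Let $\mu_j$ be the law of $X_j$. Let $S_j$ be its countable set of atoms, and let $\varrho_j$ be the density of its remaining part. Define projections
$$f_{j,k}=1_{\{\varrho_j\le k\}\setminus S_j}(X_j).$$
Let $e_{j,k}$ be the sum of $f_{j,k}$ and the spectral projections of the first $k$ atoms. Then $e_{j,k}\uparrow1$. Let $\mathcal A$ be the unital C\*-algebra generated by the $X_j$, the $f_{j,k}$ and the spectral projections of all atoms.

**Step 1: choice of energy.** Put $I_\nu=[\lambda-1/\nu,\lambda+1/\nu]$, and let $\mu_s$ be the singular part of $\mu$. For $\mu_s$-almost every $\lambda$ we have $\mu(I_\nu)/|I_\nu|\to\infty$.

Fix $i,j$ and $w\in\mathcal M$. The positive measures
$$\eta_k(B)=\tau\big(w(X)^*(1-e_{j,k})w(X)\,E(B)_{ii}\big)$$
are dominated by a multiple of $\mu$ and decrease to zero. Hence $d\eta_k/d\mu\to0$ $\mu$-almost everywhere. By (1) and the Lebesgue–Besicovitch differentiation theorem, for $\mu$-almost every $\lambda$ the limit in Lemma 1 satisfies
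$$\|\pi\big((1-e_{j,k})w(X)\big)v_i\|^2=\frac{d\eta_k}{d\mu}(\lambda).$$
So for $\mu_s$-almost every $\lambda$ we have both $\mu(I_\nu)/|I_\nu|\to\infty$ and
$$\pi(e_{j,k})z\to z\quad\text{as }k\to\infty\qquad(z\in W).\tag{12}$$
Fix such a $\lambda$. Write $\ell^j_{\pi(X),v}(T)=\operatorname{Tr}(TJ_j)$. Here $J_j$ is self-adjoint, with range in $W$.

**Step 2: two commutators.** By freeness, $L^2(M)=\mathcal K_j\otimes L^2(\mu_j)$, where $\mathcal K_j$ is the closed span of $1$ and the reduced words not ending in the $j$th algebra. For $i\ne j$, left multiplication by $X_i$ acts only on $\mathcal K_j$. Left multiplication by $X_j$ acts only on the first factor of $(\mathcal K_j\ominus\mathbb C1)\otimes L^2(\mu_j)$. On $1\otimes L^2(\mu_j)$ it is multiplication by the coordinate $x$.

Suppose $D$ is bounded on $L^2(\mu_j)$ and $[D,x]=\sum f\,\Pi\,f'$ is a finite sum with $f,f'\in\mathcal A\cap W^*(X_j)$. Then
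$$[1\otimes D,X_i]=\delta_{ij}\sum f\,\Pi\,f'.$$
Apply (2) and (3), and pass to the limit. We get $\sum\ell^j_{\pi(X),v}(\pi(f)T_\theta\pi(f'))=0$ for all tests from $\mathcal A$. Therefore
$$\sum\pi(f')J_j\pi(f)=0 .$$

Taking $D=\Pi$ shows that $J_j$ commutes with $\pi(X_j)$.

Next put $f=f_{j,k}$ and take the truncated singular integral part of $L_{\mu_j}$:
$$D\phi(x)=f(x)\;\mathrm{p.v.}\!\int\frac{f(y)\phi(y)\varrho_j(y)}{y-x}\,dy .$$
The $L^2$ bound for the Hilbert transform gives $\|D\|\le\pi k$. Moreover, $[D,x]=f\Pi f$. Hence
$$\pi(f_{j,k})J_j\pi(f_{j,k})=0.\tag{13}$$

**Step 3: a critical point.** The finite-rank operator $J_j$ commutes with $\pi(X_j)$, so we can write
$$J_j=\sum_p\epsilon_{jp}|z_{jp}\rangle\langle z_{jp}|,\qquad \pi(X_j)z_{jp}=t_{jp}z_{jp},$$
with signs $\epsilon_{jp}=\pm1$ and, for each $j$, orthogonal nonzero vectors $z_{jp}\in W$.

Each $t_{jp}$ lies in $S_j$. Otherwise $z=z_{jp}$ is annihilated by the image under $\pi$ of every atomic spectral projection of $X_j$. Then (12) gives $\pi(f_{j,k})z\to z$, and (13) gives $\langle J_jz,z\rangle=0$, a contradiction.

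By (8), the point $(A,v,z)$ is now a critical point, with value $\lambda$, of
$$\langle P(A)v,v\rangle-\sum_{j,p}\epsilon_{jp}\langle(A_j-t_{jp})z_{jp},z_{jp}\rangle .$$
Here the $A_j$ range over self-adjoint matrices, $v$ ranges over the unit sphere, and the $z_{jp}$ are unconstrained. Indeed, the derivative in $A_j$ vanishes by the formula for $J_j$. The other derivatives vanish by the eigenvector equations.

There are countably many such polynomials, since each is specified by a dimension and finitely many signs and atoms. By Lemma 2, $\mu_s$ is carried by a countable set. This proves (b). ∎
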